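\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\cb{{\mathcal B}}\def\cc{{\mathcal C}}\def\ce{{\mathcal E}}
\def\cf{{\mathcal F}}\def\ch{{\mathcal H}}\def\cn{{\mathcal N}}
\def\cp{{\mathcal P}}\def\cz{{\mathcal Z}}
\def\sC{{\mathsf C}}\def\sB{{\mathsf B}}
\def\br{{\mathbb R}}\def\one{{\mathbf 1}}
\def\a{\alpha}\def\b{\beta}\def\g{\gamma}\def\d{\delta}
\def\s{\sigma}\def\o{\omega}\def\r{\rho}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Lim}{Lim}

\begin{document}

\title[2-forms on carpets]
{Stokes, de Rham and Hodge theorems for differential 2-forms on three-dimensional Sierpinski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

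\begin{abstract}
We construct a self-similar de Rham complex with non-trivial 2-forms on the three-dimensional Sierpinski carpet, and on every symmetric carpet in $\br^3$ whose holes are disjoint interior boxes. Its first differential is the derivation associated with Brownian motion, and its second is a closed local curl. We prove: i) a Stokes formula and the existence of vector potentials; ii) de Rham and Hodge theorems, which recover the \v{C}ech cohomology in every degree; iii) two-sided Weyl bounds for the Maxwell operator. These bounds involve a new exponent $\b>2$, which also gives the order of every non-zero eigenvalue of the combinatorial Maxwell operators on the approximating complexes.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Purpose of the work}
This paper gives a meaning to Stokes' formula
\[
\int_{\partial s}\a=\int_s d\a
\]
on a fractal $K$ of topological dimension two, and derives from it a de Rham--Hodge theory. The model case is the carpet obtained from a cube by removing the central one of its 27 subcubes and iterating. It has zero volume, and its second \v{C}ech cohomology has one generator for each cavity.

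Our starting point is the work of Cipriani, Guido, Isola and Sauvageot \cite{CGIS} on the Sierpinski gasket. They integrate 1-forms, in the sense of \cite{CS}, along edges, recover them from their periods, and prove a Hodge theorem. Their complex ends in degree one, since they show that a closable local exterior derivative on 1-forms must vanish. Related results hold on finitely ramified fractals \cite{IRT} and on Dirichlet spaces of topological dimension one \cite{HT1}.

Much less is known in higher degree. One may take exterior powers of the module of 1-forms \cite{HT2,HK}. These vanish wherever the module has rank one, and the resulting curl need not be closable \cite{HT2}. One may instead try to renormalize the Hodge Laplacians of approximating complexes. This programme was put forward in \cite{ACSY,BLS}, with numerical evidence in the case of carpets; the $L^2$-invariants of such complexes were studied in \cite{CGI}. There are also non-local complexes on general metric spaces \cite{BSSS}. We know of no earlier construction of a non-zero, closed, local exterior derivative on the 1-forms of a self-similar Sierpinski carpet.

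\medskip
There are two difficulties.

The first is that 2-forms need a renormalization of their own, while the Markov property, on which the scalar theory rests, has no analogue for them. We use the fact that an exact 2-cochain is an electrical current in a dual network where every cavity is a short circuit. The conductance of this network grows by a factor $\r_2$ at each step, and the cavities force $\r_2$ to exceed the length scaling factor $l$. For a solid cube $\r_2=l$, and the flux of a square integrable divergence-free field through a square just fails to be defined. On $K$ the strict inequality makes it a continuous functional.

The second is that 1-forms and 2-forms then live in Hilbert spaces built with different scale factors, and no wedge product is available to connect them. Moreover finite energy functions on $K$ need not be continuous, so the Riemann sums of \cite{CGIS} cannot be used. We connect the two spaces through averaged line integrals and a convergent series of local cochain homotopies.

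\subsection{Main results}
Let $X_n$ be the cubical complex obtained after $n$ steps, made of $N^n$ cubes. We first establish the existence of $\r_2$, with estimates which are uniform in $n$ (Theorem \ref{thm:res}). They yield a self-similar Hilbert $C(K)$-module $\ch^2$ of 2-forms, in which locally exact forms are dense (Theorem \ref{thm:dense}).

Let $d_0$ be the derivation of the standard Dirichlet form, with values in its tangent module $\ch^1$. To $\a\in\ch^1$ we attach the cochain $\Pi_n\a$ of its averages along the edges of $X_n$, and we consider the forms for which
\[
\sup_n\ \r_2^n\sum_{s\text{ face of }X_n}|\Pi_n\a(\partial s)|^2<\infty .
\]
Our central result, Theorem \ref{thm:stokes}, says that these forms are dense, that they can be integrated along closed edge paths, and that their integrals around faces are the fluxes of a 2-form $d_1\a$. The operator $d_1$ is closed, local and self-similar, and
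\[
0\longrightarrow L^2(K)\xrightarrow{\ d_0\ }\ch^1\xrightarrow{\ d_1\ }\ch^2\longrightarrow0
\]
is a complex with closed ranges. Every closed 1-form is exact, and a locally exact 2-form has a vector potential precisely when its periods around the cavities vanish. Every class in $\check H^2(K,\br)$ has a unique harmonic representative, and these representatives are dense among harmonic forms (Theorem \ref{thm:hodge}).

Finally, the non-zero spectrum of the Maxwell operator $d_1^*d_1$ is discrete, with
\[
\lambda_j\asymp j^{\b/d_f},\qquad \b=\frac{\log(\r_2/\r_1)}{\log l},
\]
where $d_f$ is the Hausdorff dimension and $\r_1$ is the scale factor of the Dirichlet form. The $j$-th non-zero eigenvalue of the combinatorial Maxwell operator of $X_n$ is comparable with $l^{-\b n}\lambda_j$, uniformly in $n$ and $j$ (Theorem \ref{thm:spec}). Thus $\b$ is the analogue of the walk dimension for electromagnetic waves. It is always larger than $2$ (Theorem \ref{thm:two}), and it can differ from the walk dimension of Brownian motion (Remark \ref{rem:two}).

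Several tools come from earlier work. The reflection of currents is due to Barlow and Bass \cite{BB90}, see also \cite{McG}. Averaging to obtain a self-similar energy goes back to Kusuoka and Zhou \cite{KZ}, and the description of a module by cells to \cite{IRT}. We use Whitney forms \cite{Wh} and bounded cochain maps in the spirit of \cite{AFW}.

The inner product of $\ch^2$ depends on a Banach limit. The spaces, the operator $d_1$ and the exponent $\b$ do not. We do not prove that this inner product is unique, nor that the rescaled combinatorial eigenvalues converge, and we do not treat ambient dimension above three.

\section{The space of 2-forms on the carpet}

\subsection{Preliminary notions}
Let $I=[0,1]^3$ and let $l\ge3$ be an integer. Fix a non-empty family of pairwise disjoint closed boxes, with vertices in $l^{-1}\mathbb Z^3$, which lie in the interior of $I$ and are permuted by the symmetries of $I$. Removing their interiors leaves $N$ cubes $w_1(I),\dots,w_N(I)$, where the $w_i$ are homotheties of ratio $1/l$. Throughout, $K$ is the attractor of these maps, $d_f=\log N/\log l$, and $\mu$ is the normalized Hausdorff measure. The constants in $\lesssim$ and $\asymp$ depend only on $K$ and on choices made once and for all.

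For $\s\in\Sigma_n=\{1,\dots,N\}^n$ put $w_\s=w_{\s_1}\circ\dots\circ w_{\s_n}$. We call $Q_\s=w_\s(I)$ an \emph{$n$-cube} and $K_\s=w_\s(K)$ an \emph{$n$-cell}. The images of the boxes under $w_\s$, $\s\in\Sigma_{n-1}$, are the \emph{cavities of generation $n$}. Any two cavities are disjoint. The $n$-cubes, with their faces, edges and vertices, form a complex $X_n$ with the following properties.
\begin{itemize}
\item[(G1)] $X_n$ is $I$ minus the interiors of the cavities of generation at most $n$. It is simply connected, and the boundaries of these cavities form a basis of $H_2(X_n)$.
\item[(G2)] Each $n$-face is a union of $l^2$ faces of $X_{n+1}$. Hence it lies in $K$.
\item[(G3)] The $n$-cubes containing a given vertex are connected through faces, since at most one cavity contains that vertex.
\end{itemize}

Let $\sC^k_n$ be the real $k$-cochains of $X_n$, with coboundary $\d$ and $\ell^2$ norm $|\cdot|$. We write $|\cdot|_Y$ for the norm of the restriction to a subcomplex $Y$. For $k\le2$, subdivision defines maps $r_n:\sC^k_{n+m}\to\sC^k_n$ compatible with $\d$. There are also pull-backs $w_\s^*:\sC^k_{n+m}\to\sC^k_m$, $\s\in\Sigma_n$. Set $\sB_n=\d\sC^1_n$. By (G1), a 2-cochain lies in $\sB_n$ if and only if it vanishes on the boundary of every $n$-cube and of every cavity of generation at most $n$. For $\o\in\sC_n^2$ put
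\[
D_n(\o)=\sum_{\s\in\Sigma_n}\ \sum_{s\text{ face of }Q_\s}\o(s)^2 .
\]
Then $D_n(\o)\asymp|\o|^2$, and $D_{n+m}(\o)=\sum_{\s\in\Sigma_n}D_m(w_\s^*\o)$ for $\o\in\sC^2_{n+m}$.

\medskip
The set $K$ is a generalized Sierpinski carpet. It therefore carries a regular, strongly local Dirichlet form $(\ce,\cf)$ on $L^2(K,\mu)$, invariant under the symmetries of $I$, with the following properties \cite{BB99,BBKT,Hi,Ka}. A continuous function $f$ belongs to $\cc=\cf\cap C(K)$ if and only if every $f\circ w_i$ does, and then
\[
\ce[f]=\r_1\sum_i\ce[f\circ w_i]
\]
for a constant $\r_1>0$. Sub-Gaussian heat kernel bounds hold, with walk dimension $d_w=\log(N\r_1)/\log l$.

Let $\ch^1$ be the tangent module and $d_0:\cf\to\ch^1$ the derivation \cite{CS}. The forms $g\,d_0f$, with $f,g\in\cc$, span a dense subspace, and $\|g\,d_0f\|^2$ is the integral of $g^2$ against the energy measure of $f$. Bounded Borel functions act on $\ch^1$, and $\one_{\{f=0\}}d_0f=0$ for $f\in\cc$ \cite[Theorem 4.3.8]{CF}. The pull-backs $w_\s^*(g\,d_0f)=(g\circ w_\s)\,d_0(f\circ w_\s)$ satisfy
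\begin{equation}\label{ss1}
\|\a\|^2=\r_1^n\sum_{\s\in\Sigma_n}\|w_\s^*\a\|^2,\qquad
\r_1^n\|w_\s^*\a\|^2\le\|\one_{K_\s}\a\|^2 .
\end{equation}
The heat kernel bounds give, for some $a\ge1$, the Poincar\'e inequality \cite{GHL}
\begin{equation}\label{PI}
\inf_{c\in\br}\int_{B(x,t)}|f-c|^2d\mu\lesssim t^{d_w}\|\one_{B(x,at)}d_0f\|^2 .
\end{equation}
In particular $d_0\cf$ is closed. We denote by $\pi$ the orthogonal projection of $\ch^1$ onto $(d_0\cf)^\perp$.

\subsection{Exact cochains as electrical currents}
Place a node at the centre of every cube and every face of $X_n$. Join each cube to its six faces by unit resistors, and identify all the face nodes of each cavity. Call this network $\cn_n$. A \emph{current} is a flow obeying Kirchhoff's node law except at the faces in $\partial I$. Recording the flow through each face identifies currents with elements of $\sB_n$, and their energy with $D_n$.

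Let $R_n$ be the effective resistance of $\cn_n$ between $\{x_1=0\}$ and $\{x_1=1\}$. The unit current $J$ between these faces has energy $R_n$ and vanishes on the rest of $\partial I$. The voltage $V_1$ with boundary values $0$ and $1$ has energy $1/R_n$. By uniqueness, $V_1$ is invariant under the symmetries fixing $x_1$, and $x_1\mapsto1-x_1$ changes it into $1-V_1$. So $V_1=1/2$ on the middle plane and on the cavities meeting it, and the maximum principle gives
\begin{equation}\label{half}
0\le V_1\le\tfrac12\ \text{ where }x_1\le\tfrac12,\qquad
\tfrac12\le V_1\le1\ \text{ where }x_1\ge\tfrac12 .
\end{equation}
We define $V_2,V_3$ similarly. The current $J$ enters and leaves with the same distribution $\theta$, which is invariant under the symmetries of a square.

Divide $I$ into $l^2$ columns parallel to the first axis. Let $n_c$ be the number of $1$-cubes in the column $c$, and put $\kappa=\sum_c1/n_c$. Some column meets a cavity, so $\kappa>l$.

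\begin{lem}\label{lem:col}
$R_{n+1}\le R_n/\kappa$.
\end{lem}
\begin{proof}
In each $1$-cube of the column $c$ put a copy of $J$ multiplied by $1/(\kappa n_c)$. Consecutive copies match, and what enters a cavity along a column leaves it along the same column. This is a unit flow of energy $R_n/\kappa$.
\end{proof}

\begin{lem}\label{lem:ext}
Let $\o\in\sC^2_n$ satisfy $\d\o=0$. For every $m$ there is $\tilde\o\in\sC^2_{n+m}$, linear in $\o$, such that $r_n\tilde\o=\o$ and
\[
w_\s^*\tilde\o\in\sB_m,\qquad D_m(w_\s^*\tilde\o)\lesssim R_m D_0(w_\s^*\o),\qquad\s\in\Sigma_n .
\]
If $\o(s)=0$, then $\tilde\o$ vanishes on all the subfaces of $s$.
\end{lem}
\begin{proof}
In $\cn_m$, keep $J$ on the resistors in $\{x_1<x_2\}$. Put its reversed mirror image on those in $\{x_1>x_2\}$, and zero on those in the mirror. At a node fixed by the reflection, the node law holds by antisymmetry. Every other node has all its resistors on one side, because a cavity which meets the mirror is invariant. So the node law holds there as well. We obtain a current of energy at most $2R_m$, entering through $\{x_1=0\}$ and leaving through $\{x_2=0\}$, with distribution $\theta$ on both.

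Take linear combinations of its images under the symmetries of $I$. Any six numbers $c_s$ with zero sum are then realized by a current with outflow $c_s\theta$ on the face $s$ of $I$ and energy $\lesssim R_m\sum c_s^2$. Apply this in each $n$-cube, to the outward values of $\o$. The pieces agree on common faces.
\end{proof}

The next estimate is the one that fails for a solid cube.

\begin{lem}\label{lem:trace}
If $\o\in\sB_m$ and $s$ is a face of $I$, then $\o(s)^2\lesssim D_m(\o)/R_m$.
\end{lem}
\begin{proof}
Assume $m\ge1$ and $s=\{x_1=0\}$. By summation by parts and Cauchy--Schwarz, it suffices to find a function $v$ on $\cn_m$, of energy $\lesssim1/R_m$, which is $1$ on $s$ and $0$ on the other five faces of $I$.

For $1\le j\le m$ let $\Lambda_j$ be the set of $j$-cubes touching $s$. On $Q\in\Lambda_j$ consider copies of the voltages $V_1,V_2,V_3$ of $\cn_{m-j}$. Let $b_j$ be the minimum of $1$, of $2(1-V_1)$, and of the following functions for $i=2,3$:
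\[
2V_i\ \text{ if $Q$ touches }\{x_i=0\},\qquad 2(1-V_i)\ \text{ if $Q$ touches }\{x_i=1\}.
\]
Set $b_j=0$ outside these cubes. By symmetry of the voltages, the definitions agree on common faces. Cavities of generation at most $j$ lie in $\{x_1\ge l^{-j}\}$, where $b_j=0$. So $b_j$ is a function on $\cn_m$. It vanishes on the five other faces of $I$, and its energy in each $j$-cube is at most $12/R_{m-j}$.

By \eqref{half}, $b_j=1$ at all nodes with $x_1\le l^{-j}/2$ whose distance from the four faces adjacent to $s$ is at least $l^{-j}/2$. In particular $b_m=1$ on $s$, and $v=\max_jb_j$ has the required boundary values.

Call a cube of $\Lambda_j$ \emph{covered} if $j\ge2$ and $b_{j-1}=1$ throughout it. At most $4l^{j+1}$ cubes of $\Lambda_j$ are uncovered. On a resistor lying in a covered cube, $v$ is constant. On any other resistor, its increment is bounded by the largest increment of the $b_j$. Hence, by Lemma \ref{lem:col}, the energy of $v$ is at most a constant times
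\[
\sum_{j=1}^m\frac{l^j}{R_{m-j}}\le\frac1{R_m}\sum_{j\ge1}\Big(\frac l\kappa\Big)^j\lesssim\frac1{R_m}.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:res}
There is $\r_2\ge\kappa>l$ such that $R_n\asymp\r_2^{-n}$. Moreover
\begin{equation}\label{mono}
D_n(r_n\o)\lesssim\r_2^mD_{n+m}(\o),\qquad\o\in\sB_{n+m}.
\end{equation}
\end{thm}
\begin{proof}
Lemma \ref{lem:trace}, applied in each $n$-cube, gives $D_n(r_n\o)\lesssim D_{n+m}(\o)/R_m$. For the unit current of $\cn_{n+m}$ this yields $R_nR_m\lesssim R_{n+m}$. Extending the unit current of $\cn_n$ by Lemma \ref{lem:ext} yields $R_{n+m}\lesssim R_nR_m$. The assertions follow from Fekete's lemma and Lemma \ref{lem:col}.
\end{proof}

\subsection{Exact and locally exact 2-forms}
A \emph{flux} is a sequence $\o=(\o_n)$ with $\o_n\in\sC^2_n$ and $r_n\o_{n+1}=\o_n$. Equivalently, it is an additive function $\o(s)$ of oriented faces of all levels.

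\begin{dfn}
An \emph{exact 2-form} is a flux with $\o_n\in\sB_n$ for all $n$ and $\sup_n\r_2^nD_n(\o_n)<\infty$. These form a space $\cb$, on which we set
\[
\|\o\|^2=\Lim_n\r_2^nD_n(\o_n),
\]
where $\Lim$ is a fixed Banach limit.
\end{dfn}

By \eqref{mono} and the shift invariance of $\Lim$,
\begin{equation}\label{ss2}
\|\o\|^2\asymp\sup_n\r_2^nD_n(\o_n),\qquad \|\o\|^2=\r_2\sum_i\|w_i^*\o\|^2 .
\end{equation}
Hence $\cb$ is a Hilbert space. The functionals $\o\mapsto\o(s)$ are continuous and separate points, so a bounded sequence converges weakly as soon as its values on each face converge.

Let $\o\in\sC^2_n$ with $\d\o=0$. Let $m\to\infty$ along an ultrafilter in Lemma \ref{lem:ext}, using \eqref{mono} to bound each fixed level. We obtain a flux $E\o$, linear in $\o$, with
\begin{equation}\label{E}
(E\o)_n=\o,\qquad w_\s^*E\o\in\cb,\qquad\|w_\s^*E\o\|\lesssim|\o|_{Q_\s},\qquad\s\in\Sigma_n .
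\end{equation}
It vanishes on all subfaces of an $n$-face where $\o$ vanishes. If $\o\in\sB_n$, then $E\o\in\cb$ and $\|E\o\|\lesssim\r_2^{n/2}|\o|$.

\begin{dfn}
Let $\cp_n$ be the space of families $(\o_\s)_{\s\in\Sigma_n}$ in $\cb$, with squared norm $\r_2^n\sum_\s\|\o_\s\|^2$. By \eqref{ss2}, restriction to subcubes embeds $\cp_n$ isometrically in $\cp_{n+1}$. The space $\ch^2$ of \emph{2-forms} is the completion of $\bigcup_n\cp_n$.

A flux $\o$ is \emph{locally exact} if, for some $n$, $w_\s^*\o\in\cb$ for all $\s\in\Sigma_n$. Such fluxes form a subspace $\cz$ of $\ch^2$, containing the closed subspace $\cb=\cp_0$.
\end{dfn}

Let $p_\s$ be the orthogonal projection of $\ch^2$ which keeps only the components in $Q_\s$. A function $g\in C(K)$ acts as the norm limit of $\sum_{\s\in\Sigma_n}g(w_\s(0))p_\s$. Thus $\ch^2$ is a Hilbert $C(K)$-module, and $(\r_2^{1/2}w_i^*)_i$ identifies it with the sum of $N$ copies of itself.

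Although 2-forms are defined through faces, the faces carry none of their energy. Let $q_n$ be the sum of the $p_\s$ over the $n$-cubes touching $\partial I$.

\begin{lem}\label{lem:nomass}
$q_n\to0$ strongly.
\end{lem}
\begin{proof}
By density and self-similarity it suffices to consider $\o\in\cb$. By symmetry it suffices to treat the cubes $\Lambda_n$ touching $\{x_1=0\}$. Put $M_n=\sum_{Q_\s\in\Lambda_n}\|p_\s\o\|^2$. Let $\Lambda_n'$ consist of the $n$-cubes outside $\Lambda_n$ whose parent is in $\Lambda_{n-1}$. Their total energy is $t_n=M_{n-1}-M_n$, and $\sum t_n<\infty$. By \eqref{ss2}, for $m\ge n$ these cubes contribute $\lesssim t_n$ to $\r_2^mD_m(\o_m)$.

Let $L_n=\r_2^n\sum\o(s)^2$, summed over the cubes of $\Lambda_n$ and their four faces $s$ parallel to the first axis. Each such face consists of $l$ faces of the same kind at level $n+1$, and of $l(l-1)$ faces of cubes in $\Lambda'_{n+1}$. Therefore
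\[
L_n^{1/2}\le(l/\r_2)^{1/2}L_{n+1}^{1/2}+Ct_{n+1}^{1/2}.
\]
Since $L_n$ is bounded and $l<\r_2$, we get $L_n\to0$. For a cube of $\Lambda_n$, the face in $\{x_1=l^{-n}\}$ is a union of faces of cubes in $\Lambda'_{n+1}$. The flux through its sixth face is determined by the other five. So the contribution of $\Lambda_m$ to $\r_2^mD_m(\o_m)$ tends to zero.

For $m>n$, the $m$-cubes inside $\Lambda_n$ belong to $\Lambda_m$ or lie in a cube of some $\Lambda'_j$, $n<j\le m$. Letting $m\to\infty$ gives $M_n\lesssim\sum_{j>n}t_j$, which tends to zero.
\end{proof}

\begin{thm}\label{thm:dense}
Locally exact 2-forms are dense in $\ch^2$.
\end{thm}
\begin{proof}
Let $\o\in\cb$. Replace by zero the values of $\o_{n+1}$ on $\partial I$. This creates an excess flow in some $(n+1)$-cubes. Send each excess to a cavity of the parent $n$-cube, along a path of bounded length inside that parent. We obtain $\o'\in\sC^2_{n+1}$ with $\d\o'=0$ and $|\o'|\lesssim|\o_{n+1}|$. By \eqref{E}, the forms $\zeta_n=E\o'$ lie in $\cz$, are bounded in $\ch^2$, and vanish on every face in $\partial I$.

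Let $Q_\s$ be a $k$-cube disjoint from $\partial I$. For $n\ge k$, the form $w_\s^*\zeta_n$ lies in $\cb$ and agrees with $w_\s^*\o$ up to level $n+1-k$. Hence it converges weakly to $w_\s^*\o$. Thus $(1-q_k)(\zeta_n-\o)\to0$ weakly for each $k$, and $\zeta_n\to\o$ weakly by Lemma \ref{lem:nomass}.

Copies of fluxes vanishing on $\partial I$ can be placed independently in the $k$-cubes, and they glue to a flux. Hence $\cp_k$ lies in the weak closure of $\cz$, which is its closure.
\end{proof}

\section{Integrals of 1-forms and potentials of 2-forms}

\subsection{From 1-forms to cochains and back}
For a vertex $x$ of $X_n$, let $U_x$ be the union of the $n$-cells containing it, and let $f_x$ be the $\mu$-mean of $f$ on $U_x$. For an edge $e$ from $x$ to $y$ put $U_e=U_x\cup U_y$. Then
\begin{equation}\label{means}
|f_y-f_x|^2\lesssim\r_1^{-n}\|\one_{U_e}d_0f\|^2,\qquad f\in\cf .
\end{equation}
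Indeed, by (G3) it suffices to compare the means on two $n$-cells with a common face. Take a ball of radius $cl^{-n}$ centred at the midpoint of this face, whose $a$-fold enlargement stays in the two cells. Apply \eqref{PI} to this ball, and apply the Poincar\'e inequality of $K$ to each cell by means of \eqref{ss1}.

By \eqref{means} there is a form $\eta_e=\one_{U_e}\eta_e$ with
\[
(d_0f,\eta_e)=f_y-f_x\quad(f\in\cf),\qquad\|\eta_e\|^2\lesssim\r_1^{-n}.
\]
We take the one of least norm. It is a unit flow along a thickened copy of $e$.

\begin{dfn}
For $\a\in\ch^1$, define $\Pi_n\a\in\sC^1_n$ by $\Pi_n\a(e)=(\a,\eta_e)$. An \emph{elementary loop} is a closed edge path $\g$ in some $X_k$. We set
\[
\int_\g\a=\lim_{n\to\infty}\Pi_n\a(\g)
\]
when the limit exists, and
\[
\Omega^1=\{\a\in\ch^1:\sup_n\r_2^n|\d\Pi_n\a|^2<\infty\}.
\]
\end{dfn}

The sets $U_e$ have bounded overlap, so
\begin{equation}\label{Pi}
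|\Pi_n\a|\lesssim\r_1^{-n/2}\|\a\|,\qquad\Pi_nd_0f=\d f_\bullet .
\end{equation}
Let $\nu$ be the number of columns with $n_c=l$. Note that $\nu\ge4(l-1)>l$.

\begin{lem}\label{lem:rho1}
$\r_1\le l/\nu<1$. In particular $\tau:=\r_2/\r_1>1$.
\end{lem}
\begin{proof}
Take $f\in\cc$ equal to $0$ near $\{x_1=0\}$ and to $1$ near $\{x_1=1\}$. For large $n$, the cochain $f_\bullet$ goes from $0$ to $1$ along $\nu^n$ disjoint segments, each made of $l^n$ edges. So $(\nu/l)^n\le|\d f_\bullet|^2\lesssim\r_1^{-n}$.
\end{proof}

To go in the other direction, choose $h_1\in\cc$ with $0\le h_1\le1$, equal to $0$ on $\{x_1=0\}$ and to $1$ on $\{x_1=1\}$. By averaging we may assume it invariant under the symmetries fixing $x_1$. Define $h_2,h_3$ by permuting coordinates. For a vertex $x=w_\s(\epsilon)$ of $X_n$, with $\epsilon\in\{0,1\}^3$, set
\[
\phi^n_x\circ w_\s=\prod_{i=1}^3h_i^{\epsilon_i}(1-h_i)^{1-\epsilon_i},
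\]
and let $\phi_x^n=0$ on the $n$-cells not containing $x$. These definitions agree on intersections of cells. They give a partition of unity in $\cc$ with $\ce[\phi^n_x]\lesssim\r_1^n$.

If $x,y$ are vertices of one $n$-cube, let $\g_{xy}$ be the edge path from $x$ to $y$ which changes the coordinates in the order $1,2,3$. It lies in every cube containing both. Summing over such pairs, define
\[
I_ng=\sum_xg(x)\phi^n_x,\qquad W_nA=\sum_{x,y}A(\g_{xy})\,\phi^n_x\,d_0\phi^n_y
\]
for $g\in\sC_n^0$ and $A\in\sC^1_n$. For all other pairs $\phi_x^nd_0\phi_y^n=0$. Therefore
\begin{equation}\label{W}
W_n\d g=d_0I_ng,\qquad\|\one_{K_\s}W_nA\|\lesssim\r_1^{n/2}|A|_{Q_\s},\qquad w_i^*W_{n+1}=W_nw_i^* .
\end{equation}

\begin{lem}\label{lem:weak}
For every $\a\in\ch^1$, we have $W_n\Pi_n\a\to\a$ weakly and $\r_1^{n/2}|\d\Pi_n\a|\to0$.
\end{lem}
\begin{proof}
By \eqref{Pi} and \eqref{W} the operators involved are uniformly bounded. So we may take $\a=g\,d_0f$ with $f,g\in\cc$ and $\|d_0f\|\le1$. Let $\varepsilon_n\to0$ be the largest oscillation of $g$ on a set $U_e$ of level $n$. Orient the edges, and put $A=\d f_\bullet$ and $A^g(e)=g(e_-)A(e)$, where $e_-$ is the source of $e$. Since $\d A=0$ and all our operators are local,
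\[
|\Pi_n\a-A^g|+|\d A^g|\lesssim\varepsilon_n\r_1^{-n/2},\qquad\|W_nA^g-gW_nA\|\lesssim\varepsilon_n .
\]
Finally $W_nA=d_0I_nf_\bullet$ is bounded and $I_nf_\bullet\to f$ uniformly. As $d_0$ is closed, $W_nA\to d_0f$ weakly.
\end{proof}

\subsection{Potentials of exact 2-forms}
If $Y$ is a finite simply connected complex, every 1-cochain on $Y$ can be written as
\begin{equation}\label{split}
A=\d g+A',\qquad|A'|\le C_Y|\d A| .
\end{equation}We apply this to two kinds of complexes. The first is the copy of $X_1$ inside an $n$-cube. The second is the union $Y_e$ of the $n$-cubes meeting an $n$-edge $e$, which deformation retracts onto $e$ by nearest point projection. Up to similarity only finitely many complexes occur, so the constants are uniform.

\begin{lem}\label{lem:homotopy}
$(i)$ There are linear maps $H_n:\sB_{n+1}\to\ch^1$ such that, for $A\in\sC^1_{n+1}$, $\o\in\sB_{n+1}$ and $\s\in\Sigma_n$,
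\[
W_{n+1}A-W_nr_nA-H_n\d A\in d_0\cf,\qquad\|\one_{K_\s}H_n\o\|\lesssim\r_1^{n/2}|\o|_{Q_\s}.
\]
$(ii)$ For $A\in\sC^1_n$ one has $\Pi_nW_nA=A+\d g+A'$, with $g\in\sC^0_n$ and $|A'|\lesssim|\d A|$.
\end{lem}
\begin{proof}
$(i)$ Let $x$ be an $n$-vertex and $y$ an $(n+1)$-vertex in a common $n$-cube. Join them by a shortest edge path $\g'_{xy}$ of $X_{n+1}$ inside the intersection of all $n$-cubes containing both. Put
\[
TA=\sum_{x,y}A(\g'_{xy})\phi_x^n\phi_y^{n+1},\qquad LA=W_{n+1}A-W_nr_nA-d_0TA .
\]
Then $T\d g=I_{n+1}g-I_nr_ng$, so $L\d g=0$. By (G1), $L=H_n\d$ for a linear map $H_n$. On $K_\s$ only terms with $x,y\in Q_\s$ contribute, hence $\|\one_{K_\s}LA\|\lesssim\r_1^{n/2}|A|_{Q_\s}$. Now apply \eqref{split} inside $Q_\s$, extending $g$ arbitrarily. Replacing $A$ by $A-\d g$ does not change $LA$, and gives the estimate.

$(ii)$ Let $T'A(x)$ be the mean on $U_x$ of $\sum_yA(\g_{xy})\phi_y^n$, and put $L'A=\Pi_nW_nA-A-\d T'A$. Since $T'\d g(x)=(I_ng)_x-g(x)$, we have $L'\d g=0$. Moreover $|L'A(e)|\lesssim|A|_{Y_e}$. By \eqref{split} on $Y_e$, this improves to $|L'A(e)|\lesssim|\d A|_{Y_e}$. Square and sum over $e$.
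\end{proof}

For $\o=\d A\in\sB_n$ put $S_n\o=\pi W_nA$. By (G1) and \eqref{W}, this does not depend on $A$.

\begin{prop}\label{prop:S}
For $\o\in\cb$ the limit $S\o=\lim_nS_n\o_n$ exists in $\ch^1$, and defines a bounded operator with
\begin{equation}\label{rate}
\|S\o-S_n\o_n\|\lesssim\tau^{-n/2}\|\o\|,\qquad\pi w_\s^*S=Sw_\s^* .
\end{equation}
Moreover, if $\pi\a=S\o$ and $\d A=\o_n$, then
\begin{equation}\label{compare}
\Pi_n\a=A+\d g+B,\qquad g\in\sC^0_n,\quad|B|\lesssim\r_2^{-n/2}\|\o\| .
\end{equation}
\end{prop}
\begin{proof}
By Lemma \ref{lem:homotopy} $(i)$, $S_{j+1}\o_{j+1}-S_j\o_j=\pi H_j\o_{j+1}$, and by \eqref{ss2} this has norm $\lesssim\tau^{-j/2}\|\o\|$. Summing over $j$ gives the convergence and its rate. The commutation with $w_\s^*$ follows from \eqref{W}, since $w_\s^*$ preserves $d_0\cf$.

If $\pi\a=S\o$, we can write $\a=W_nA+d_0f+\xi$ with $\|\xi\|\lesssim\tau^{-n/2}\|\o\|$. Apply $\Pi_n$, and use \eqref{Pi} and Lemma \ref{lem:homotopy} $(ii)$.
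\end{proof}

\subsection{The Stokes Theorem}

\begin{thm}\label{thm:stokes}
$(i)$ If $\a\in\Omega^1$, its integral exists along every elementary loop. There is a unique $d_1\a\in\cb$ such that
\[
\int_{\partial c}\a=(d_1\a)(c)
\]
for every 2-chain $c$ of every $X_k$, and
\[
\|d_1\a\|^2\asymp\sup_n\r_2^n|\d\Pi_n\a|^2\asymp\liminf_n\r_2^n|\d\Pi_n\a|^2 .
\]
$(ii)$ The operator $d_1:\Omega^1\subset\ch^1\to\ch^2$ is closed and densely defined. Its kernel is $d_0\cf$, its range is $\cb$, and $Sd_1\a=\pi\a$.

\noindent$(iii)$ One has $w_\s^*\Omega^1\subset\Omega^1$ and $d_1w_\s^*=w_\s^*d_1$. Neither $d_1$ nor $d_1^*$ enlarges supports.
\end{thm}
\begin{proof}
{\bf First step.} Suppose that $\pi\a=S\o$ with $\o\in\cb$. Applying $\d$ to \eqref{compare} gives $|\d\Pi_n\a|\lesssim\r_2^{-n/2}\|\o\|$, so $\a\in\Omega^1$. If $c$ is a 2-chain of $X_k$, its boundary consists of $O(l^n)$ edges of level $n$. Hence
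\[
|\Pi_n\a(\partial c)-\o(c)|=|B(\partial c)|\le C_c\,(l/\r_2)^{n/2}\|\o\|\longrightarrow0 .
\]
By (G1) every elementary loop is a boundary. So all the integrals exist, and they determine $\o$. In particular $S$ is injective.

{\bf Second step.} For $A\in\sC^1_n$ put
\[
\widehat W_nA=W_nA+\sum_{j\ge n}H_j(E\d A)_{j+1}.
\]
By \eqref{E} and Lemma \ref{lem:homotopy} $(i)$ the series converges, and
\[
\pi\widehat W_nA=SE\d A,\qquad\|\widehat W_nA-W_nA\|\lesssim\r_1^{n/2}|\d A| .
\]
Moreover $\widehat W_nA$ vanishes on $K_\s$ whenever $A$ vanishes on $Q_\s$.

Now let $\a\in\ch^1$ be arbitrary and put $\a_n=\widehat W_n\Pi_n\a$. By the first step $\a_n\in\Omega^1$, and by Lemma \ref{lem:weak} $\a_n\to\a$ weakly. So $\Omega^1$ is dense. Note also that $\a_n$ is supported within distance $Cl^{-n}$ of the support of $\a$.

{\bf Third step.} Suppose that $M^2=\liminf_n\r_2^n|\d\Pi_n\a|^2$ is finite. Then a subsequence of $E\d\Pi_n\a$ converges weakly in $\cb$ to some $\o$ with $\|\o\|\lesssim M$. Since $\pi\a_n=SE\d\Pi_n\a$, we obtain $\pi\a=S\o$.

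{\bf Conclusion.} The first and third steps prove $(i)$, and show that the graph of $d_1$ is
\[
\{(\a,\o)\in\ch^1\times\cb:\pi\a=S\o\}.
\]
This gives $(ii)$. The commutation in $(iii)$ follows from \eqref{rate}. It implies that $d_1\a$ vanishes on every cell where $\a$ does, so $d_1$ does not enlarge supports. Finally, let $\o$ be in the domain of $d_1^*$ and vanish on an open set $O$. If $\a$ has compact support in $O$, so do $\a_n$ and $d_1\a_n$ for large $n$. Therefore $(d_1^*\o,\a)=\lim_n(\o,d_1\a_n)=0$.
\end{proof}

\begin{rem}
The factor $\r_2$ is critical: if it is replaced by a larger number in the definition of $\Omega^1$, only exact forms remain. The description of the graph also shows that $d_1$ is unchanged if the $\eta_e$ are replaced by other flows with the same supports, divergences and norm bounds.
\end{rem}

\subsection{Hodge and de Rham Theorems}
By Theorem \ref{thm:dense}, a closable operator on $\ch^2$ which annihilates locally exact forms is zero. So the complex ends in degree two, and we call a 2-form \emph{harmonic} if it lies in $\ker d_1^*$.

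The \emph{periods} of $\o\in\cz$ are its fluxes through the boundaries of the cavities. Only finitely many of them are non-zero. Since $K=\bigcap_nX_n$, property (G1) and the continuity of \v{C}ech cohomology give $\check H^0(K,\br)=\br$ and $\check H^1(K,\br)=0$. They also identify $\check H^2(K,\br)=\varinjlim H^2(X_n,\br)$ with the finitely supported real functions on the set of cavities. All higher groups vanish.

\begin{thm}\label{thm:hodge}
$(i)$ {\rm[Hodge decomposition]} The operators $d_0,d_1$ and their adjoints have closed range, and
\[
L^2(K)=\br\oplus\ran d_0^*,\qquad
\ch^1=\ran d_0\oplus\ran d_1^*,\qquad
\ch^2=\ran d_1\oplus\ker d_1^* .
\]
$(ii)$ {\rm[de Rham theorems]} Every finitely supported family of numbers is the family of periods of a locally exact 2-form. Such a form is $d_1\a$ for some $\a\in\Omega^1$ if and only if its periods vanish. Hence $\cz/d_1\Omega^1\cong\check H^2(K,\br)$.

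\noindent$(iii)$ {\rm[Hodge theorem]} Each class in $\check H^2(K,\br)$ has exactly one harmonic representative in $\cz$, and these representatives are dense in $\ker d_1^*$.
\end{thm}
\begin{proof}
$(i)$ This follows from \eqref{PI}, Theorem \ref{thm:stokes} $(ii)$ and the closed range theorem.

$(ii)$ Suppose the prescribed periods vanish beyond generation $n$. By (G1) they are the periods of a cocycle $\o\in\sC^2_n$, hence also of $E\o\in\cz$. Conversely, let $\o\in\cz$ have zero periods. For large $n$, the cochain $\o_n$ vanishes on the boundaries of all $n$-cubes and of all cavities of generation at most $n$. So $\o_n\in\sB_n$, and $\o\in\cb=d_1\Omega^1$. Elements of $\cb$ have zero periods by definition.

$(iii)$ The harmonic representative of $\o\in\cz$ is its orthogonal projection onto $\cb^\perp=\ker d_1^*$. This lies in $\cz$, because $\cb\subset\cz$. Density follows from Theorem \ref{thm:dense}.
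\end{proof}

\section{The spectrum of the Maxwell operator}
Since $d_1$ is closed and densely defined, Maxwell's equations $\dot\a=d_1^*\o$, $\dot\o=-d_1\a$ define an isometric evolution on $\ch^1\oplus\ch^2$. Its non-zero frequencies are the square roots of the eigenvalues described below. Put $\b=\log\tau/\log l$.

\begin{thm}\label{thm:spec}
$(i)$ The restriction of $d_1^*d_1$ to $(d_0\cf)^\perp$ has compact inverse, and its eigenvalues satisfy $\lambda_j\asymp j^{\b/d_f}$.

\noindent$(ii)$ Let $\lambda_{n,1}\le\lambda_{n,2}\le\dots$ be the non-zero eigenvalues of $\d^*\d$ on $\sC^1_n$. Then
\[
\lambda_{n,j}\asymp l^{-\b n}j^{\b/d_f},\qquad n\ge0,\quad1\le j\le\dim\sB_n .
\]
\end{thm}
\begin{proof}
Write $a_j(\cdot)$ for singular values, in decreasing order.

$(i)$ By Theorem \ref{thm:stokes}, the inverse is $SS^*$. Since $\dim\sB_n\le6N^n$, estimate \eqref{rate} shows that $S$ is compact and that $a_j(S)\lesssim\tau^{-n/2}$ for $j>6N^n$.

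For the lower bound, let $e$ be a $1$-edge on the boundary of a cavity, and put $\zeta=E\d\one_e$. This is a non-zero element of $\cb$ which vanishes on every face in $\partial I$. Given numbers $c_\s$, $\s\in\Sigma_n$, there is thus $\o\in\cb$ with $w_\s^*\o=c_\s\zeta$. By \eqref{ss1}, \eqref{rate} and \eqref{ss2},
\[
\|S\o\|^2\ge\r_1^n\sum_\s\|\pi w_\s^*S\o\|^2=\r_1^n\|S\zeta\|^2\sum_\s c_\s^2=\tau^{-n}\frac{\|S\zeta\|^2}{\|\zeta\|^2}\|\o\|^2 .
\]
As $S$ is injective, $a_{N^n}(S)\gtrsim\tau^{-n/2}$. Hence $\lambda_j=a_j(S)^{-2}\asymp j^{\b/d_f}$.

$(ii)$ For $\o\in\sB_n$ let $G_n\o$ be the cochain of least norm with coboundary $\o$. Then $\lambda_{n,j}=a_j(G_n)^{-2}$. Applying \eqref{compare} to $\a=SE\o$, and using \eqref{Pi}, gives
\[
|G_n\o|\lesssim\r_1^{-n/2}\|SE\o\|+|\o|,\qquad\o\in\sB_n .
\]
On the other hand, \eqref{W} and \eqref{rate} give
\[
\|S\o\|\lesssim\r_1^{n/2}|G_n\o_n|+\tau^{-n/2}\|\o\|,\qquad\o\in\cb .
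\]
Recall that $E:\sB_n\to\cb$ has norm $\lesssim\r_2^{n/2}$, and that $\o\mapsto\o_n$ has norm $\lesssim\r_2^{-n/2}$. By the min-max principle,
\[
a_j(G_n)\lesssim\tau^{n/2}a_j(S)+1,\qquad\tau^{n/2}a_j(S)\lesssim a_j(G_n)+1 .
\]
For $j\le\dim\sB_n$ we have $a_j(G_n)\gtrsim1$, because $\d$ is uniformly bounded, and $\tau^{n/2}a_j(S)\gtrsim1$ by $(i)$. So the additive constants can be dropped.
\end{proof}

\begin{rem}\label{rem:two}
By Theorem \ref{thm:res} and Lemma \ref{lem:rho1},
\[
l^{\b-d_w}=\frac{\r_2}{N\r_1^2}\ge\frac{\kappa\nu^2}{Nl^2}.
\]
For $l=15$ and a central cubical cavity of side $13/15$ we have $N=1178$, $\nu=56$ and $\kappa=169/2+56/15$. The right hand side then exceeds $1.04$, so $\b>d_w$. On this carpet the exact and the co-exact parts of the Hodge Laplacian on 1-forms obey different scaling laws.
\end{rem}

\appendix
\section{The exponent $\b$ is larger than two}
The slicing below is the one behind Schulgasser's inequality for composite media \cite{Sch}, and by itself gives $\b\ge2$. Strictness comes from the fluctuations among slices, which we detect by Erd\H os' antichain argument \cite{Er}. For the corresponding inequality $d_w>2$ see \cite{Ka}.

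\begin{thm}\label{thm:two}
For every carpet $K$ as in Section 2, $\b>2$.
\end{thm}
\begin{proof}
The horizontal layers of $n$-cubes are indexed by words $u\in\{0,\dots,l-1\}^n$. The layer $u$ projects onto a planar complex $P_u$, a square with disjoint rectangular holes. It is obtained by iterating the symmetric patterns $P_{u_1},\dots,P_{u_n}$. Build the planar analogue of $\cn_n$ on $P_u$, with every hole shorted, and let $\varrho(u)$ be its resistance between $\{x_1=0\}$ and $\{x_1=1\}$.

{\bf First step.} Superposing currents confined to the layers gives
\[
\sum_u\varrho(u)^{-1}\le R_n^{-1}\lesssim\r_2^n .
\]
Next take $f\in\cc$ equal to $0$ near $\{x_2=0\}$ and to $1$ near $\{x_2=1\}$, and let $n$ be large. On the lower surface of the layer $u$, use $f_\bullet$ as a stream function: the flow across an edge is the increment of $f_\bullet$ along it. This is a unit flow for $P_u$. Hence
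\[
\sum_u\varrho(u)\le2|\d f_\bullet|^2\lesssim\r_1^{-n}.
\]
If $u$ is chosen uniformly at random, we conclude that
\begin{equation}\label{slices}
\mathbb E[\varrho]\,\mathbb E[\varrho^{-1}]\lesssim(\tau/l^2)^n .
\end{equation}
It remains to show that the left hand side is unbounded.

{\bf Second step.} We claim that $\varrho(uu')\asymp\varrho(u)\varrho(u')$, uniformly in the words $u,u'$. The upper bound is the argument of Lemma \ref{lem:ext}, carried out in the plane.

For the lower bound, let $v$ be the voltage of $P_u$ with boundary values $0$ and $1$. Define $g$ at a vertex of $P_u$ to be the value of $v$ on the hole, or on the side $\{x_1=0\}$ or $\{x_1=1\}$, containing that vertex. If there is none, use the value at the centre of an adjacent square. Then $|\d g|^2\lesssim1/\varrho(u)$. In each square of $P_u$, compose the bilinear interpolation of $g$ with the two voltages $(V_1,V_2)$ of $P_{u'}$. The results agree on common sides and are constant on holes. They form an admissible function for $P_{uu'}$, of energy $\lesssim|\d g|^2/\varrho(u')$. The claim follows.

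{\bf Conclusion.} The pattern $P_0$ has no holes, so $\varrho(0^k)=2$. Choose a digit $b$ such that $P_b$ has a hole. The argument of Lemma \ref{lem:col} shows that $\varrho(b^k)$ decays exponentially. By the second step we can fix $k$ so that
\[
\varrho(u\,b^k\,u')\le\tfrac12\varrho(u\,0^k\,u')\qquad\text{for all }u,u' .
\]
Cut a random word of length $n$ into blocks of length $k$, and call a block \emph{special} if it is $0^k$ or $b^k$. Condition on the positions of the special blocks, say $p$ in number, and on all other digits. The $2^p$ remaining possibilities are equally likely. For any $t>0$, those with $t<\varrho\le2t$ form an antichain, so by Sperner's theorem their probability is at most $2^{-p}\binom p{\lfloor p/2\rfloor}$. Since $p\to\infty$ in probability,
\[
\sup_{t>0}\mathbb P(t<\varrho\le2t)\longrightarrow0\qquad\text{as }n\to\infty .
\]
If the left hand side of \eqref{slices} were bounded by $M$, Markov's inequality would place $\varrho$ in $[\mathbb E[\varrho]/(4M),\,4\mathbb E[\varrho]]$ with probability at least $1/2$. This is a contradiction, so $\tau>l^2$.
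\end{proof}

\end{document}
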